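\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb R}
\def\bE{\mathbb E}
\def\eps{\varepsilon}
\def\pf{p_{\mathrm{free}}}
\def\RS{\mathrm{RS}}
\def\SDP{\mathrm{SDP}}
\def\wh{\widehat}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{The Gabay--Toulouse Line and the Semidefinite Relaxation of the SK Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We apply the reduction method of Brennecke and Yau to vector spins, for which its temperature condition turns out to be sharp. For the Sherrington--Kirkpatrick model with $d\geq2$ components in a uniform field, we prove that the replica symmetric formula holds exactly up to the Gabay--Toulouse line. We show this in weak fields, and in all fields if the self-overlap is pinned. At zero temperature and $d=\infty$, the model becomes the semidefinite relaxation of $\mathbb Z_2$ synchronization. Here we prove the prediction of Javanmard, Montanari and Ricci-Tersenghi for the optimal value and the optimizer, at every signal strength above the threshold.
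\end{abstract}

\section{Introduction}

Consider $N$ spins $\sigma_i=(\sigma_i^1,\dots,\sigma_i^d)$ on the unit sphere of $\R^d$, $d\geq2$, with energy
\begin{equation}\label{eq:H}
H_N(\sigma)=\frac\beta2\sum_{i,j=1}^N G_{ij}\,\sigma_i\cdot\sigma_j+h\sum_{i=1}^N\sigma_i^1 .
\end{equation}
Here $\beta,h>0$ and $G$ is a GOE matrix, whose entries have variance $1/N$ off the diagonal and $2/N$ on it. All integrals over spheres refer to the uniform probability measure. The free energy of this vector Sherrington--Kirkpatrick (SK) model is $p_N=N^{-1}\bE\log\int e^{H_N(\sigma)}d\sigma$.

For Ising spins, replica symmetry is predicted to end at the de Almeida--Thouless line \cite{AT}. Brennecke and Yau \cite{BY}, building on Bolthausen \cite{Bo1,Bo2}, proved the replica symmetric formula in a large part of the predicted region. The full region was obtained by Lopatto \cite{Lo}, see also \cite{KN}. For $d\geq2$, Gabay and Toulouse \cite{GT} predicted a different transition, at which the components perpendicular to the field freeze; see also \cite{CSG}. To state their prediction, fix $a\le0$ and define for a single spin $u$
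\[
\nu_y(du)=e^{yu_1+au_1^2/2-F(y)}du,\qquad f(y)=\int u_1\,d\nu_y,\qquad c(y)=\int u_2^2\,d\nu_y ,
\]
where $F(y)$ normalizes $\nu_y$. With $y=h+\beta\sqrt qZ$ and $Z$ a standard Gaussian, the self-consistent equations are
\begin{equation}\label{eq:sc}
q=Ef(y)^2,\qquad a=\beta^2(\chi_\parallel-\chi_\perp),\qquad\text{where }\chi_\parallel=Ef'(y),\quad\chi_\perp=Ec(y).
\end{equation}
They always have a solution with $a\leq0$ (see Section \ref{sec:moments}). Given such a solution, let $D=\diag(\chi_\parallel,\chi_\perp,\dots,\chi_\perp)$ and $Y=D+qe_1e_1^T$. Writing $|\cdot|$ for the Frobenius norm, we set
\[
\RS=EF(y)+\frac{\beta^2}2\chi_\perp-\frac{\beta^2}4|D|^2-\frac{\beta^2}2q\chi_\parallel .
\]
The free energy is expected to equal $\RS$ precisely as long as
\begin{equation}\label{eq:GT}
\beta^2Ec(y)^2\leq1 .
\end{equation}
Equality in \eqref{eq:GT} defines the Gabay--Toulouse (GT) line, which starts at $(\beta,h)=(d,0)$.

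The limit of $p_N$ is given by Panchenko's formula \cite{Pa}, but we know of no rigorous result that locates this line. One difficulty is that the self-overlap $R=N^{-1}\sum_i\sigma_i\sigma_i^T$ is not constant. We therefore also consider the free energy with pinned self-overlap,
\[
p_N(Y)=\frac1N\bE\log\int\exp\Big(H_N(\sigma)-\frac{N\beta^2}4|R-Y|^2\Big)d\sigma\ \leq\ p_N .
\]

\begin{theorem}\label{thm:GT}
Let $d\geq2$ and let $(q,a)$ be any solution of \eqref{eq:sc} with $a\leq0$.
\begin{itemize}
\item[1)] For all $\beta,h>0$, we have $\lim_Np_N(Y)=\RS$ if \eqref{eq:GT} holds, and $\limsup_Np_N(Y)<\RS$ if it fails.
\item[2)] There is $\delta=\delta(d)>0$ such that for $h\leq\delta$ and $\beta\leq d+\delta$, we have $\lim_Np_N=\RS$ if \eqref{eq:GT} holds, and $\limsup_Np_N<\RS$ if it fails.
\end{itemize}
\end{theorem}

Our second result concerns zero temperature and an unbounded number of components. The Gram matrix $X_{ij}=\sigma_i\cdot\sigma_j$ is then an arbitrary correlation matrix, and the ground state solves a semidefinite program. We replace the field by a signal $x\in\{-1,1\}^N$ and set
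\begin{equation}\label{eq:SDP}
\SDP_N=\max\Big\{\frac1N\tr(WX):X\succeq0,\ X_{ii}=1\Big\},\qquad W=\frac\lambda Nxx^T+G .
\end{equation}
This is the standard convex relaxation of $\mathbb Z_2$ synchronization. Montanari and Sen \cite{MS} proved that $\SDP_N\to2$ for $\lambda\leq1$ and that $\SDP_N$ stays away from $2$ for $\lambda>1$. Fei and Chen \cite{FC} found the error exponent of the resulting estimator for large $\lambda$. For fixed $\lambda>1$, Javanmard, Montanari and Ricci-Tersenghi \cite{JMR} derived exact asymptotics by the cavity method. To our knowledge, these have remained unproved.

They read as follows. For $q\in(0,1)$ and $r\geq0$, define an odd function $f:\R\to(-1,1)$ and an even function $c:\R\to(0,\infty)$ by
\begin{equation}\label{eq:fc}
y=f(y)\Big(r+\frac1{c(y)}\Big),\qquad f(y)^2+(1-q)c(y)^2=1 .
\end{equation}
With $y=\mu+\sqrt qZ$, the cavity equations are
\begin{equation}\label{eq:JMR}
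\mu=\lambda Ef(y),\qquad q=Ef(y)^2,\qquad r=Ec(y)-Ef'(y).
\end{equation}
We reuse the letters $f$ and $c$ because they play the same roles as before. Notice that the second equation says $Ec(y)^2=1$, the analogue of equality in \eqref{eq:GT}.

\begin{theorem}\label{thm:SDP}
Let $\lambda>1$. Then \eqref{eq:JMR} has exactly one solution with $\mu>0$, $q\in(0,1)$ and $r>0$, and the following limits hold in probability.
\begin{itemize}
\item[1)] $\SDP_N\to\mathcal V:=\mu^2/\lambda+2Ec(y)-2qr$.
\item[2)] Let $X_N$ be feasible in \eqref{eq:SDP} with value $\SDP_N-o(1)$. The largest eigenvalue of $X_N/N$ tends to $q$, and the sum of the squares of all other eigenvalues tends to $0$. If $v$ is a top eigenvector with $\sum_iv_i^2=N$ and $v\cdot x\geq0$, the empirical law of $(x_iv_i)_{i\leq N}$ converges to the law of $f(y)/\sqrt q$. In particular,
\[
\Big(\frac{v\cdot x}N\Big)^2\to\frac{\mu^2}{\lambda^2q},\qquad\frac1N\#\{i:x_iv_i<0\}\to P(Z>\mu/\sqrt q).
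\]
\end{itemize}
\end{theorem}

\noindent\emph{Remarks:}
\begin{itemize}
\item[1)] Both cases of Theorem \ref{thm:GT} 2) occur. For small $h$, condition \eqref{eq:GT} holds if $\beta<d$ is fixed and fails if $\beta>d$ is fixed, see the end of Section \ref{sec:GT}.
\item[2)] Theorem \ref{thm:GT} settles the GT prediction for the original model only in weak fields. In general fields it gives $\liminf p_N\geq\RS$ up to the line, but we do not exclude that another self-overlap has a larger free energy. The pinning is a self-overlap correction in the sense of \cite{Ch}; the phase boundary of the quantum SK model with such a correction was found in \cite{MW}. Theorem \ref{thm:SDP} needs no restriction of this kind, because \eqref{eq:SDP} is convex.
\end{itemize}

Let us outline the proofs. The key idea is that of \cite{BY}. After conditioning on an approximate solution $m$ of the TAP equations, the interaction is a fresh GOE matrix plus terms of finite rank. If one keeps only those configurations for which $\sigma-m$ is nearly orthogonal to the conditioning directions, the finite rank terms drop out, and what remains can be treated like a model without field. In the second moment, \cite{BY} use the restriction on one replica and a sub-Gaussian bound on the other. For Ising spins this loses a factor, because the sub-Gaussian constant of a biased spin exceeds its variance. Our main observation is that there is no loss for vector spins: the sub-Gaussian constant of $\nu_y$, in every direction, is its transverse variance $c(y)$. The second moment then produces exactly \eqref{eq:GT}.

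For Theorem \ref{thm:SDP} we make the same reduction, to matrices $X=mm^T+X'$ where $X'$ nearly vanishes on the conditioning directions. At zero temperature, an explicit choice of $X'$ takes the place of the second moment. The matching upper bound is a dual certificate. We verify it by a Gaussian comparison after conditioning, a device due to Celentano \cite{Ce}, and by a new inequality for the solutions of \eqref{eq:JMR}.

Sections \ref{sec:not} and \ref{sec:mag} contain the notation and the construction of $m$, which both proofs share. Theorem \ref{thm:GT} is proved in Sections \ref{sec:moments} and \ref{sec:GT}, and Theorem \ref{thm:SDP} in Sections \ref{sec:red} and \ref{sec:SDP}.

\section{Notation}\label{sec:not}

For $v,w\in\R^N$ we write $\la v,w\ra=v\cdot w/N$, $\|v\|^2=\la v,v\ra$ and $v\otimes w=vw^T/N$. Functions and products of vectors are taken componentwise, and a number also stands for the corresponding constant vector or multiple of the identity. A configuration $\sigma$ is viewed as $d$ vectors $\sigma^\ell\in\R^N$, and $R(\sigma,\tau)$ is the $d\times d$ matrix with entries $\la\sigma^\ell,\tau^{\ell'}\ra$. The random part of $H_N$ has covariance $N\beta^2|R(\sigma,\tau)|^2/2$.

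The symbol $E$ averages over auxiliary Gaussian variables, and $\bE$ over the disorder. We write ``whp'' for ``with probability tending to one as $N\to\infty$''. Constants $C$, and those in $O(\cdot)$, depend only on the parameters of the model and on the chosen solution of \eqref{eq:sc} or \eqref{eq:JMR}.

We use the semicircle law, $\|G\|_{\rm op}\to2$, and Gaussian concentration for Lipschitz functions. The latter shows that each free energy below deviates from its mean by $t$ with probability at most $2e^{-Nt^2/C}$. We also use the Sudakov--Fernique inequality \cite[Theorem 2.2.3]{AdT}: if two bounded Gaussian processes have equal means and $\Var(A_w-A_{w'})\leq\Var(B_w-B_{w'})$ for all $w,w'$, then $\bE\sup A\leq\bE\sup B$.

\section{Construction of the Local Magnetizations}\label{sec:mag}

This section is Bolthausen's construction \cite{Bo1,Bo2}. We give it for a general nonlinearity, with martingale increments as in \cite{Mo}, and include the short proofs.

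Let $\xi_{-1},\xi_0,\dots,\xi_k$ be independent standard Gaussian vectors in $\R^N$. Let $f_j=f_j(z_{-1},\dots,z_{j-1})$, $1\leq j\leq k$, be functions that are orthonormal for the standard Gaussian measure. Set $\phi_j=f_j(\xi_{-1},\dots,\xi_{j-1})$, and let $Q$ be the projection onto $\{\phi_1,\dots,\phi_k\}^\perp$.

\begin{lemma}\label{lm:cond}
One can realize $G$ together with a GOE matrix $\tilde G$ that is independent of the $\xi_j$, such that in probability
\[
\Big\|G-Q\tilde GQ-\sum_{j=1}^k(\xi_j\otimes\phi_j+\phi_j\otimes\xi_j)\Big\|_{\rm op}\to0 .
\]
\end{lemma}
\begin{proof}
Let $\wh\phi_j$ be the Gram--Schmidt vectors of the $\phi_j$, completed by a fixed rule in case of degeneracy. Let $Q_j$ project onto $\{\wh\phi_1,\dots,\wh\phi_j\}^\perp$. With independent $\eta_j\sim\mathcal N(0,2/N)$, put
\[
G_j=Q_k\tilde GQ_k+\sum_{i=j}^k\big((Q_i\xi_i)\otimes\wh\phi_i+\wh\phi_i\otimes(Q_i\xi_i)+\eta_i\,\wh\phi_i\otimes\wh\phi_i\big).
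\]
The vector $\wh\phi_j$ is determined by $(\xi_i)_{i<j}$, and $G_j$ arises from $G_{j+1}$ by adding an independent GOE row and column in this direction. By downward induction, $G_j$ is therefore a GOE matrix on the range of $Q_{j-1}$, conditionally on $(\xi_i)_{i<j}$. We take $G=G_1$. The claim follows because $\|\wh\phi_j-\phi_j\|$, $\|Q_j\xi_j-\xi_j\|$ and $\eta_j$ tend to zero.
\end{proof}

\begin{prop}\label{prop:mag}
Let $f$ be smooth, bounded, Lipschitz and strictly increasing. Suppose that $y\sim\mathcal N(h,\beta^2q)$ satisfies $Ef(y)\neq0$, $Ef(y)^2=q$ and $\beta^2Ef'(y)^2\leq1$. For every $\eps>0$ there are $k$, functions $f_j$ as above and numbers $\gamma_j>0$ with $t_k=\sum_j\gamma_j^2\in[q/2,q]$, such that the vectors
\[
\mathbf y=h+\beta\sum_{j=1}^k\gamma_j\xi_j+\beta\sqrt{q-t_k}\,\xi_0,\qquad m=f(\mathbf y)
\]
satisfy whp
\begin{equation}\label{eq:TAP}
\Big\|m-\sum_{j=1}^k\gamma_j\phi_j\Big\|\leq\eps,\qquad\big\|\beta Gm-(\mathbf y-h)-\beta^2Ef'(y)\,m\big\|\leq\eps .
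\end{equation}
\end{prop}
\begin{proof}
Let $\psi(t)=Ef(y_1)f(y_2)$, where $y_1,y_2$ are jointly Gaussian copies of $y$ with covariance $\beta^2t$. Then $\psi(0)>0$ and $\psi(q)=q$. For $t<q$ we have $\psi'(t)=\beta^2Ef'(y_1)f'(y_2)\in(0,1)$, because $f'$ is not constant. Hence the sequence $t_0=0$, $t_{j+1}=\psi(t_j)$ increases strictly to $q$.

Set $\gamma_j^2=t_j-t_{j-1}$, $M_{-1}=0$ and
\[
M_j(z_1,\dots,z_j)=E_Zf\Big(h+\beta\sum_{i\leq j}\gamma_iz_i+\beta\sqrt{q-t_j}\,Z\Big).
\]
For $j\geq0$ this is a martingale with $EM_j^2=t_{j+1}$, so the functions $f_j=(M_{j-1}-M_{j-2})/\gamma_j$ are orthonormal. The vector $\wh m=\sum_j\gamma_j\phi_j=M_{k-1}(\xi_1,\dots,\xi_{k-1})$ satisfies $\|m-\wh m\|^2\to q-t_k$.

By Gaussian integration by parts, $\la\xi_j,\wh m\ra$ tends to $\beta\gamma_jEf'$ for $j<k$, and to $0$ for $j=k$. Lemma \ref{lm:cond} thus gives
\[
G\wh m=\sum_j\gamma_j\xi_j+\beta Ef'\,(\wh m-\gamma_k\phi_k)+o(1).
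\]
Since $\gamma_k\to0$ and $t_k\to q$, both bounds hold for large $k$.
\end{proof}

\section{Conditional Moments of the Reduced Partition Function}\label{sec:moments}

In this section and the next, $f$ and $c$ are the functions in \eqref{eq:sc}. The following lemma is an anisotropic vector version of the Kearns--Saul inequality \cite{KS}. Deriving Gaussian bounds from the location of zeros goes back to Newman \cite{Ne}, and the zero-free region in the proof is of the type studied in \cite{LS}.

\begin{lemma}\label{lm:subg}
Let $a\leq0$. For all $y\in\R$ and $t\in\R^d$,
\[
\int e^{t\cdot(u-f(y)e_1)}\nu_y(du)\leq e^{c(y)|t|^2/2}.
\]
In particular, the covariance matrix of $\nu_y$ is at most $c(y)$, and $f'\leq c$.
\end{lemma}
\begin{proof}
Define the entire function $\Phi$ by $\Phi(x,z^2)=\int e^{xu_1+zu_2+au_1^2/2}du$. We first show that
\begin{equation}\label{eq:LY}
\Phi(x,z^2)\neq0\qquad\text{if }|\re z|>|\im x|.
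\end{equation}
For $a=0$ we have $\Phi(x,z^2)=P(x^2+z^2)$. Here $P(w)=\prod_n(1+w/j_n^2)$, and the $j_n$ are the positive zeros of the Bessel function $J_{d/2-1}$. Let $P_n$ be the partial products. Suppose that $|\re z|>|\im x|$ and that $x^2+z^2$ is real. Then $|\im z|\leq|\re x|$, and so $x^2+z^2>0$. Hence the even polynomial $z\mapsto P_n(x^2+z^2)$ has all its zeros in the strip $|\re z|\leq|\im x|$.

Let $p$ be any nonconstant even polynomial with zeros in this strip, and let $\epsilon>0$. To the right of the strip, $|p(z+\epsilon)|>|p(z-\epsilon)|$ and $\re(p'/p)>0$. Therefore the operators $\cosh(\epsilon\partial_z)$ and $1+\epsilon z^{-1}\partial_z$ keep the zeros in the strip. They also preserve evenness and the leading coefficient. By the Lie product formula, the same holds for $e^{|a|\Delta/2}$, where $\Delta=\partial_z^2+(d-2)z^{-1}\partial_z$ is the radial Laplacian of $\R^{d-1}$. This means that
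\[
EP_n\Big(x^2+\big(z+\sqrt{|a|}Z_2\big)^2+|a|\sum_{\ell=3}^dZ_\ell^2\Big)
\]
does not vanish for $\re z>|\im x|$. Since $|P_n(w)|\leq e^{\sqrt{|w|}}$, these functions converge locally uniformly to $e^{|a|/2}\Phi(x,z^2)$. Hurwitz's theorem gives \eqref{eq:LY}.

By continuity we may assume $t_1\neq0$. Consider
\[
g(s)=\Phi\big(y+st_1,\ s|t|^2-s^2t_1^2\big).
\]
Put $\rho=|t|^2/(2t_1)$ and write $st_1=\rho(1-\cos\theta)$ with $\theta=\theta_1+i\theta_2$. The arguments of $\Phi$ are then $x=y+\rho-\rho\cos\theta$ and $z^2$ with $z=\rho\sin\theta$. If $s$ is not real, then $\sin\theta_1\neq0$ and
\[
|\re z|=|\rho\sin\theta_1|\cosh\theta_2>|\rho\sin\theta_1\sinh\theta_2|=|\im x|.
\]
So $g$ is a real entire function of exponential type with only real zeros, and it is positive on $[0,1]$. By Hadamard's factorization, $\log g$ is concave on $[0,1]$. Consequently
\[
\log\frac{g(1)}{g(0)}\leq\frac{g'(0)}{g(0)}=t_1f(y)+\frac{c(y)|t|^2}2 .
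\]
By rotational symmetry in $(u_2,\dots,u_d)$, we have $g(1)/g(0)=\int e^{t\cdot u}d\nu_y$.
\end{proof}

Since $f'\leq c\le1$, the right hand sides of \eqref{eq:sc} map the set of $(q,a)\in[0,1]\times[-\beta^2,0]$ continuously into itself. A solution therefore exists by Brouwer's theorem, and $q>0$ because $h>0$.

Assume now \eqref{eq:GT}. Then $\beta^2Ef'^2\leq1$, so Proposition \ref{prop:mag} applies for any $\eps\in(0,1)$. Let $\pf=\bigotimes_i\nu_{\mathbf y_i}$ and $\wh\sigma_i=\sigma_i-m_ie_1$. We define $S$ as the set of $\sigma$ such that
\begin{equation}\label{eq:S}
\max_{\ell,j}|\la\wh\sigma^\ell,\phi_j\ra|\leq\frac\eps k,\qquad|R(\wh\sigma,\wh\sigma)-D|\leq\eps,\qquad\frac1N\sum_ic(\mathbf y_i)\wh\sigma_i\wh\sigma_i^T\preceq Ec^2+\eps .
\end{equation}
The first restriction is the one of \cite{BY}. The third is the weighted version that Lemma \ref{lm:subg} calls for. Under $\pf$, the $\wh\sigma_i$ are independent, bounded and centered, with covariance at most $c(\mathbf y_i)$. Chebyshev's inequality and the law of large numbers for $\mathbf y$ show that $\pf(S)\geq1/2$ whp. The reduced partition function is
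\[
Z_S=\int_S\exp\Big(\frac{N\beta}2\sum_\ell\la\wh\sigma^\ell,\tilde G\wh\sigma^\ell\ra-\frac{N\beta^2}4|R(\wh\sigma,\wh\sigma)|^2\Big)\pf(d\sigma).
\]
Let $\tilde\bE$ be the expectation over $\tilde G$, conditionally on the $\xi_j$.

\begin{lemma}\label{lm:mom}
Assume \eqref{eq:GT}. Then $\tilde\bE Z_S=\pf(S)$, and $\tilde\bE Z_S^2\leq e^{C\eps N}$ for large $N$. Moreover, $N^{-1}\log Z_S\geq-C\sqrt\eps$ whp.
\end{lemma}
\begin{proof}
The Gaussian integrals give the first moment and
\[
\tilde\bE Z_S^2=\int_S\int_Se^{N\beta^2|R(\wh\sigma,\wh\tau)|^2/2}\,\pf(d\sigma)\pf(d\tau).
\]
Since $|R(\wh\sigma,\wh\tau)|\leq4$, we may replace $\beta^2$ by $\beta_1^2=\beta^2/(1+2\beta^2\eps)$ at the cost of a factor $e^{C\eps N}$. By \eqref{eq:GT}, $\kappa=\beta_1^2(Ec^2+\eps)<1$. Fix $\tau\in S$ and let $\Gamma$ be a $d\times d$ matrix of independent standard Gaussians. We drop the restriction on $\sigma$, apply Lemma \ref{lm:subg}, and then use the last condition in \eqref{eq:S} for $\tau$:
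\begin{align*}
\int e^{N\beta_1^2|R(\wh\sigma,\wh\tau)|^2/2}\pf(d\sigma)&=E\int\exp\Big(\frac{\beta_1}{\sqrt N}\sum_i\wh\sigma_i\cdot\Gamma\wh\tau_i\Big)\pf(d\sigma)\\
&\leq E\exp\Big(\frac{\beta_1^2}{2N}\sum_ic(\mathbf y_i)|\Gamma\wh\tau_i|^2\Big)\leq Ee^{\kappa|\Gamma|^2/2}=(1-\kappa)^{-d^2/2}.
\end{align*}
This proves the second moment bound. If $\pf(S)\geq1/2$, the Paley--Zygmund inequality shows that $Z_S\geq1/4$ with conditional probability at least $e^{-C\eps N}$. Gaussian concentration in $\tilde G$ yields the last claim.
\end{proof}

\section{Proof of Theorem \ref{thm:GT}}\label{sec:GT}

We need two upper bounds. The first is Guerra's replica symmetric bound \cite{Gu}. Let $\mathcal Y$ be the set of positive semidefinite $d\times d$ matrices of trace one.

\begin{lemma}\label{lm:gue}
For $Y'\in\mathcal Y$ and $K\succeq0$, and with $\mathbf Z$ a standard Gaussian in $\R^d$,
\[
p_N(Y')\leq\Psi(Y',K):=E\log\int e^{(he_1+\beta\sqrt K\mathbf Z)\cdot u+\beta^2u\cdot(Y'-K)u/2}du-\frac{\beta^2}4\big(|Y'|^2-|K|^2\big).
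\]
\end{lemma}
\begin{proof}
The exponent in $p_N(Y')$ contains the terms $\frac\beta2\sum_{i,j}G_{ij}\sigma_i\cdot\sigma_j-\frac{N\beta^2}4|R|^2$. Replace them by
\[
\sqrt t\,\frac\beta2\sum_{i,j}G_{ij}\sigma_i\cdot\sigma_j-t\frac{N\beta^2}4|R|^2+\sqrt{1-t}\,\beta\sum_i\sigma_i\cdot\sqrt K\mathbf Z_i-(1-t)\frac{N\beta^2}2\tr(KR).
\]
By Gaussian integration by parts, the $t$-derivative of the free energy is the two-replica average of $\frac{\beta^2}4(|K|^2-|R(\sigma,\tau)-K|^2)$. This is at most $\beta^2|K|^2/4$. At $t=0$ the integral factorizes over the sites.
\end{proof}

The second bound is a comparison with Gaussian spins.

\begin{lemma}\label{lm:iso}
For every $\eta>0$ there is $\delta_0>0$ such that for $h\leq\delta_0$ and $\beta\leq d+\delta_0$, whp
\[
\frac1N\log\int_{|R-1/d|\geq\eta}e^{H_N(\sigma)}d\sigma\leq\frac{\beta^2}{4d}-\delta_0 .
\]
\end{lemma}
\begin{proof}
We work on the event $\|G\|_{\rm op}\leq3$. Changing $(\beta,h)$ by $\delta_0$ changes $H_N$ by $O(\delta_0N)$. It thus suffices to take $h=0$ and $\beta<d$, and to find a gap that does not depend on $\beta$. By compactness, it is enough to integrate over $\{R\in B\}$, where $B$ is a ball of small radius $\rho$ around a given $Y'\in\mathcal Y\setminus\{1/d\}$. We write $o_\rho(1)$ for errors that vanish as $N\to\infty$ and then $\rho\to0$, uniformly in $\beta<d$.

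If $Y'e=0$ for a unit vector $e$, then $\{R\in B\}$ has measure at most $(e^{t\rho}\int e^{-t(e\cdot u)^2}du)^N$ for every $t>0$. For suitable $t$ and $\rho$, this beats the bound $H_N\leq3dN/2$.

Let now $Y'$ be invertible and $L=d-(Y')^{-1}\neq0$. Let $\tau_i\sim\mathcal N(0,1/d)$ be independent Gaussian spins in $\R^d$. Since $E|\tau_1|^2=1$, Jensen's inequality in $|\tau_1|^2$ gives
\[
\Delta:=\log Ee^{\tau_1\cdot L\tau_1/2}-\log\int e^{u\cdot Lu/2}du>0 .
\]
Tilting by $L$ turns the law of $\tau_i$ into $\mathcal N(0,Y')$. We use this tilt for a lower bound on the probability that $R(\tau,\tau)\in B$, and for a Chernoff bound on the measure of $\{R(\sigma,\sigma)\in B\}$. The ratio of the latter to the former is then at most $e^{-N(\Delta-o_\rho(1))}$.

Let $\bE_O$ average over the eigenvectors of $G$. The quantity $N^{-1}\log\bE_Oe^{H_N(\tau)}$ depends on $\tau$ only through $R(\tau,\tau)$, and it varies by $o_\rho(1)$ on $B$. Also $\tr R(\tau,\tau)=1+o_\rho(1)$ on $B$. With $\theta=\beta/d$, we obtain
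\begin{align*}
\bE_O\int_{R\in B}e^{H_N}d\sigma&\leq e^{N(\beta^2/(2d)-\Delta+o_\rho(1))}\,\bE_OE_\tau\,e^{H_N(\tau)-\beta^2\sum_i|\tau_i|^2/(2d)}\\
&=e^{N(\beta^2/(2d)-\Delta+o_\rho(1))}\det(1+\theta^2-\theta G)^{-d/2}.
\end{align*}
The determinant formula is valid whp, since $\theta<1$, and $N^{-1}\log\det(1+\theta^2-\theta G)\to\theta^2/2$ by the semicircle law. The total exponent is $\beta^2/(4d)-\Delta+o_\rho(1)$. Markov's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GT}]
1) Let $K_t=qe_1e_1^T+te_2e_2^T$. Then $\Psi(Y,K_0)=\RS$, so $p_N(Y)\leq\RS$. Let $[\,\cdot\,]$ denote the single spin average that belongs to $\Psi(Y,K_t)$. Integration by parts gives, as $t\downarrow0$,
\[
\partial_t\Psi(Y,K_t)=\frac{\beta^2}2\big(t-E[u_2]^2\big)=\frac{\beta^2t}2\big(1-\beta^2Ec^2\big)+o(t).
\]
If \eqref{eq:GT} fails, then $\Psi(Y,K_t)<\RS$ for some $t>0$, and Lemma \ref{lm:gue} proves the claim.

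Suppose that \eqref{eq:GT} holds. The following estimates are valid whp, uniformly in $\sigma\in S$. By the first condition in \eqref{eq:S}, Lemma \ref{lm:cond} and \eqref{eq:TAP},
\[
\la\wh\sigma^\ell,G\wh\sigma^\ell\ra=\la\wh\sigma^\ell,\tilde G\wh\sigma^\ell\ra+O(\eps),\qquad\la\wh\sigma^\ell,m\ra=O(\eps).
\]
In particular $R(\sigma,\sigma)=Y+O(\eps)$, so the pinning term is $O(\eps N)$. Next,
\[
\frac{H_N(\sigma)}N-\la\mathbf y,\sigma^1\ra=\frac\beta2\sum_\ell\la\wh\sigma^\ell,G\wh\sigma^\ell\ra+\la\beta Gm+h-\mathbf y,\wh\sigma^1\ra+\frac12\la m,\beta Gm\ra-\la\mathbf y-h,m\ra .
\]
The second term is $O(\eps)$ by \eqref{eq:TAP}. We have $\la\mathbf y-h,m\ra\to\beta^2q\chi_\parallel$, and hence $\la m,\beta Gm\ra=2\beta^2q\chi_\parallel+O(\eps)$. So the last two terms cancel up to $O(\eps)$. We restrict the pinned integral to $S$ and change the measure to $\pf$. Its normalized logarithm is then at least
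\[
EF(y)-\frac a2Y_{11}+\frac{\beta^2}4|D|^2+\frac1N\log Z_S-O(\eps).
\]
Since $\tr Y=1$, we have $aY_{11}=\beta^2\tr(DY)-\beta^2\chi_\perp$, and the first three terms add up to $\RS$. Lemma \ref{lm:mom} and concentration give $\liminf p_N(Y)\geq\RS-C\sqrt\eps$. We let $\eps\to0$.

2) We first show that $(q,a)\to(0,0)$ as $\delta\to0$, uniformly over all solutions in the window $h\le\delta$, $\beta\le d+\delta$. By compactness, it suffices to show that $(0,0)$ is the only solution with $a\leq0$ when $h=0$ and $\beta\leq d$.

For $y>0$, $f(y)$ is the $\nu_y$-average of $|u_1|\tanh(y|u_1|)$, so it is increasing in $a$. At $a=0$ we have $f'<1/d$ for $y\neq0$, because $f'\leq c$ and $f^2+f'+(d-1)c=1$. Hence $|f(y)|<|y|/d$ for all $a\leq0$ and $y\ne0$, which forces $q=0$. At $y=0$, integration by parts along rotations of the $(u_1,u_2)$ plane gives $f'-c=a\int u_1^2u_2^2\,d\nu_0$. Moreover $f'(0)\leq1/d\leq1/2$, so
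\[
\int u_1^2u_2^2\,d\nu_0=\frac1{d-1}\int u_1^2(1-u_1^2)\,d\nu_0<\frac{f'(0)(1-f'(0))}{d-1}\leq\frac1{d^2}.
\]
The equation $a=\beta^2(f'-c)$ now forces $a=0$. It follows that $Y\to1/d$ and $\RS-\beta^2/(4d)\to0$ as $\delta\to0$.

By \eqref{eq:sc}, $Y$ is a critical point of $\Psi(\cdot,K_0)$. The second derivative of this function in a traceless symmetric direction $A$ is
\[
\frac{\beta^4}4E\Var(u\cdot Au)-\frac{\beta^2}2|A|^2 ,
\]
where the variance refers to the single spin measure. For the uniform measure it equals $2|A|^2/(d(d+2))$, and $\beta^2<d(d+2)$. So there is $\eta>0$ such that, for small $\delta$, $\Psi(\cdot,K_0)$ is strictly concave on $\mathcal Y_\eta=\{Y'\in\mathcal Y:|Y'-1/d|\leq\eta\}$, with unique maximizer $Y$. Decreasing $\delta$ further, Lemma \ref{lm:iso} shows that the contribution of $\{R\notin\mathcal Y_\eta\}$ is whp at most $e^{N(\RS-\delta_0/2)}$.

Cover $\mathcal Y_\eta$ by balls of radius $\rho$. The integral over the ball around $Y'$ is at most $e^{N\beta^2\rho^2/4}$ times the integral pinned at $Y'$. By Lemma \ref{lm:gue} and concentration, we get for every $t\geq0$
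\[
\limsup_Np_N\leq\max\Big\{\RS-\frac{\delta_0}2,\ \max_{Y'\in\mathcal Y_\eta}\min\big(\Psi(Y',K_0),\Psi(Y',K_t)\big)\Big\}.
\]
This is at most $\RS$. If \eqref{eq:GT} fails, it is strictly smaller for the value of $t$ found in 1). If \eqref{eq:GT} holds, the lower bound follows from $p_N\geq p_N(Y)$.
\end{proof}

To verify Remark 1), let $h\to0$. If $\beta<d$, then $\beta^2Ec^2\to\beta^2/d^2<1$. If $\beta>d$, consider a limit point of solutions. If it has $q=0$, then $c(0)\geq1/d$ and $\beta^2c(0)^2>1$. If it has $q>0$, the Gaussian Poincar\'e inequality for the odd nonlinear function $f$ gives $q<\beta^2qEf'^2\leq\beta^2qEc^2$. In both cases \eqref{eq:GT} fails for small $h$.

\section{The Reduced Semidefinite Program}\label{sec:red}

From now on $\lambda>1$, and $f,c$ are the functions in \eqref{eq:fc}. Conjugating by $\diag(x)$, we may assume that $x=(1,\dots,1)$. Differentiation of \eqref{eq:fc} gives
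\begin{equation}\label{eq:der}
c'=-f\omega,\qquad cf'=(1-f^2)\omega,\qquad\text{where }\omega=\frac{c^2}{1+rc(1-f^2)}.
\end{equation}
Thus $0<f'\leq c\leq(1-q)^{-1/2}$, and $f'<c$ for $y\neq0$. Both $f$ and $c$ are Lipschitz, and $1/c\leq1+|y|$.

\begin{lemma}\label{lm:ex}
The system \eqref{eq:JMR} has a solution with $\mu>0$, $q\in(0,1)$ and $r>0$.
\end{lemma}
\begin{proof}
For $\mu,r\geq0$, $q\in[0,1]$ and $y=\mu+\sqrt qZ$, let
\[
\mathcal P(\mu,q,r)=E\max_{|s|\leq1}\Big(2ys+2\sqrt{(1-q)(1-s^2)}-rs^2\Big)+rq-\frac{\mu^2}\lambda .
\]
For $q\in(0,1)$, the maximum is attained at $s=f(y)$, and
\[
\partial_\mu\mathcal P=2(Ef-\mu/\lambda),\qquad\partial_q\mathcal P=Ef'-Ec+r,\qquad\partial_r\mathcal P=q-Ef^2 .
\]
As $Ef^2$ decreases strictly to $0$ in $r$, there is then a unique minimizer in $r\geq0$. The function $P(\mu,q)=\inf_r\mathcal P$ is upper semicontinuous, is differentiable for $q\in(0,1)$, and tends to $-\infty$ as $\mu\to\infty$. So it attains its maximum.

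We show that a maximizer is interior. Let $q=\epsilon^2$, $\alpha=\sqrt{1-\lambda^{-2}}$ and $\mu=\lambda\epsilon\alpha$. Insert for $s$ the truncation of $\epsilon(\alpha+Z/\lambda)$ to $[-1,1]$, which has $Es^2\leq q$. This gives
\[
P\geq2+\epsilon^2(\lambda+\lambda^{-1}-2)+o(\epsilon^2)>2
\]
for small $\epsilon$. On the other hand, $P(0,q)\leq2E\sqrt{qZ^2+1-q}\leq2$ by the choice $r=0$, and $P(\mu,0)\leq2$ by letting $r\to\infty$.

Finally, at $r=0$ we have $Ec^2=E(y^2+1-q)^{-1}\to\infty$ as $q\to1$. For $q$ close to $1$, this means that $\partial_r\mathcal P>0$ at $r=0$, so $P=\mathcal P(\mu,q,0)$. This function is strictly decreasing in $q$, which excludes $q=1$.

At an interior maximizer, $\mu=\lambda Ef$ and $r=Ec-Ef'>0$. Since $r>0$, also $\partial_r\mathcal P=0$.
\end{proof}

Fix any such solution and write $\chi=Ec$. Recall that $Ec^2=1$. We use repeatedly the identity
\begin{equation}\label{eq:ibp}
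E[yg]=\mu Eg+qEg' .
\end{equation}
For $g=f$, together with $yf=1/c-(1-q)c+rf^2$, it gives two expressions for $\mathcal V$:
\begin{equation}\label{eq:val}
\mathcal V=\lambda(Ef)^2+2qEf'+2(1-q)\chi=E[1/c]+\chi .
\end{equation}
They will be the primal and the dual value. The next inequality ensures that the signal does not destroy dual feasibility.

\begin{lemma}\label{lm:stab}
Let $t=E[fc]/E[f^2c]$ and $V=E[c(1-tf)^2]$. Then $\lambda V<1$.
\end{lemma}
\begin{proof}
Put $A=E[f\omega]$ and $B=1-E[(1-2f^2)\omega]$. From $Ec^2=1$ and $c^2-\omega=rc(1-f^2)\omega$ we get
\begin{equation}\label{eq:B}
B=E\big[\omega\big(2f^2+\eta(1-f^2)^{3/2}\big)\big]>0,\qquad\text{where }\eta=r/\sqrt{1-q}.
\end{equation}
Apply \eqref{eq:ibp} to $g=c$ and $g=fc$, and use $yc=f(1+rc)$. This gives
\begin{equation}\label{eq:two}
\mu\chi=Ef+rE[fc]+qA,\qquad\mu E[fc]=rE[f^2c]+qB .
\end{equation}
Hence $\mu V-Ef=q(A-tB)$. Since $\mu=\lambda Ef$, we must show $A<tB$. Suppose on the contrary that $A\geq tB$.

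By \eqref{eq:der}, $c-f'=r(1-f^2)\omega+f^2\omega/c$, and the left hand side has mean $r$. Therefore
\[
E[yf\omega]=E[f^2\omega/c]+rE[f^2\omega]=rB .
\]
Also $yf\omega=f^2c\,(1+rc)/(1+rc(1-f^2))\geq f^2c$. So $rB\geq E[f^2c]$, and \eqref{eq:two} yields
\begin{equation}\label{eq:t}
\mu t\geq r+q/r .
\end{equation}
Let $\kappa=\mu/q$. Given $|y|$, the sign of $y$ has mean $\theta=\tanh(\kappa|y|)$. From $\theta\leq\kappa|y|$ we get $A=E[|f|\omega\theta]\leq\kappa rB$. Our assumption thus implies $t\leq\kappa r$, and by \eqref{eq:t},
\begin{equation}\label{eq:al}
\mu^2/q\geq1+q/r^2 .
\end{equation}
From $|y|\geq r|f|$ and concavity we get $\theta\geq|f|\tanh(\kappa r)$, so $t\geq\tanh(\kappa r)$. By \eqref{eq:t}, also $t>1/(\kappa r)$. As $\tanh(5/4)>4/5$, it follows that $t>4/5$.

If $\eta\geq1/4$, then
\[
2f^2+\eta(1-f^2)^{3/2}\geq\tfrac{13}8f^2+\tfrac14\geq\tfrac54|f| .
\]
By \eqref{eq:B}, this gives $B\geq\frac54A$, contradicting $A\geq tB$. So $\eta<1/4$.

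Set $T=q/(1-q)$. By \eqref{eq:al}, $\mu^2/q\geq1+16T$. Moreover $c^2\leq1+T$ and $rc\leq\eta$, so $E[c^2y^2]=E[f^2(1+rc)^2]\leq25q/16$. Jensen's inequality for the probability density $c^2$ now gives
\[
e^{-25/224}\leq E\big[c^2e^{-y^2/(14q)}\big]\leq(1+T)\Big(\frac87\Big)^{-1/2}e^{-\mu^2/(16q)}\leq e^{T}e^{-1/16}e^{-1/16-T}=e^{-1/8},
\]
where we used $\log(8/7)\geq1/8$. This is false, because $25/224<1/8$.
\end{proof}

Since $Ef'^2<Ec^2=1$, Proposition \ref{prop:mag} applies with $\beta=1$ and $h=\mu$. Fix a small $\eps>0$, let $\mathbf y$ and $m$ be the resulting vectors, and write $\mathbf c=c(\mathbf y)$. The lower bound comes from the reduced program, in which $X-mm^T$ is built from vectors asymptotically orthogonal to all $\phi_j$ and $\xi_j$ with $1\le j\leq k$.

\begin{lemma}\label{lm:primal}
Whp, $\SDP_N\geq\mathcal V-C\eps$.
\end{lemma}
\begin{proof}
Let $L\geq\eps^{-2}$ be an integer. Extend the system in Lemma \ref{lm:cond} by a Lanczos type chain,
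\[
\phi_{k+1}=\mathbf c\,\xi_{-1},\qquad\phi_{j}=\mathbf c\,\xi_{j-1}\quad(k+2\leq j\leq k+L^2).
\]
The extended system is orthonormal because $Ec^2=1$. The new vectors $\phi_j,\xi_j$ are asymptotically orthogonal to the old ones, so \eqref{eq:TAP} still holds up to $o(1)$. For $i,j>k$, $\la\phi_i,\xi_j\ra$ tends to $\chi$ if $i=j+1$, and to $0$ otherwise.

Divide the new indices into $L$ consecutive blocks of length $L$. Let $v^\ell$ be $L^{-1/2}$ times the sum of the $\phi_j$ in block $\ell$. By Lemma \ref{lm:cond},
\[
\la v^\ell,Gv^\ell\ra\to2\chi(1-1/L).
\]
Moreover $v_i^\ell=\mathbf c_ig_i^\ell$, where the $g_i\in\R^L$ are independent standard Gaussian vectors, independent of $\mathbf y$. By \eqref{eq:fc}, the vectors
\[
\sigma_i=\big(m_i,\ \sqrt{1-q}\;\mathbf c_i\,g_i/|g_i|\big)\in\R^{1+L}
\]
have unit length, so their Gram matrix is feasible. Since $E(|g_i|/\sqrt L-1)^2\leq2/L$, replacing $|g_i|$ by $\sqrt L$ changes its value by $O(\eps)$. Thus, whp,
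\[
\SDP_N\geq\lambda\la m,1\ra^2+\la m,Gm\ra+2(1-q)\chi-C\eps .
\]
By \eqref{eq:TAP}, $\la m,Gm\ra=2qEf'+O(\eps)$. The claim follows from \eqref{eq:val}.
\end{proof}

We return to the system without the chain. The dual certificate is $\Lambda=\diag(1/\mathbf c_i+\chi)$. By \eqref{eq:fc} and \eqref{eq:JMR}, $\Lambda m=\mathbf y+Ef'\,m$. Hence \eqref{eq:TAP} gives whp
\begin{equation}\label{eq:null}
\|(\Lambda-W)m\|\leq2\eps .
\end{equation}
For $\|w\|=1$, let $\mathfrak d(w)$ be the $2$-Wasserstein distance between the empirical law of $(\mathbf y_i,w_i)_{i\le N}$ and the law of $(y,c(y)Z')$, where $Z'$ is an independent standard Gaussian.

\begin{lemma}\label{lm:dual}
There is $\kappa_0>0$, independent of $\eps$, such that whp all $w\perp m$ with $\|w\|=1$ satisfy
\[
\la w,(\Lambda-W)w\ra\geq\kappa_0\,\mathfrak d(w)^2-C\eps .
\]
\end{lemma}
\begin{proof}
Set $\kappa_0=(1-\lambda V)\sqrt{1-q}/4$, which is positive by Lemma \ref{lm:stab}. Define
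\[
U(w)=2\sum_{j=1}^k\la\phi_j,w\ra\la\xi_j,w\ra+\lambda\la w,1\ra^2-\la w,\Lambda w\ra+\kappa_0\mathfrak d(w)^2 .
\]
By Lemma \ref{lm:cond}, we must bound the supremum of $\la Qw,\tilde GQw\ra+U(w)$ by $C\eps$. Let $g$ be an independent standard Gaussian vector. For $v,v'\in\R^N$, the variance of the increment of $2\|v\|\la g,v\ra$ exceeds that of $\la v,\tilde Gv\ra$ by
\[
\frac2N\Big[\big(\|v\|^2-\|v'\|^2\big)^2+2\big(\|v\|\|v'\|-\la v,v'\ra\big)^2\Big]\geq0 .
\]
We apply the Sudakov--Fernique inequality conditionally on the $\xi_j$, and Gaussian concentration to both suprema. It then suffices to show that whp
\begin{equation}\label{eq:SF}
2\|Qw\|\la g,Qw\ra+U(w)\leq C\eps\qquad\text{for all unit }w\perp m .
\end{equation}
All errors $o(1)$ below are uniform in $w$.

We have $\la g,Qw\ra=\la g,w\ra+o(1)$. The vector $(\la\phi_1,w\ra,\dots,\la\phi_k,w\ra,\|Qw\|)$ has length $1+o(1)$. Its inner product with $\gamma=(\gamma_1,\dots,\gamma_k,0)$ is at most $\eps$ in absolute value, by \eqref{eq:TAP} and $w\perp m$. So it lies within $C\eps$ of a unit vector $e\perp\gamma$. Put $g_e=\sum_{j\le k}e_j\xi_j+e_{k+1}g$. The left hand side of \eqref{eq:SF} is at most
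\begin{equation}\label{eq:quad}
2\la g_e,w\ra-\la w,w/\mathbf c\ra-\chi+\lambda\la w,1\ra^2+\kappa_0\mathfrak d(w)^2+C\eps .
\end{equation}
For each fixed $e\perp\gamma$, $g_e$ is a standard Gaussian vector independent of $\mathbf y$. The law of large numbers holds uniformly in $e$ by compactness. With $w'=w-\mathbf cg_e$, it gives
\[
\la g_e,\mathbf cg_e\ra=\chi+o(1),\qquad\la w',m\ra=o(1),\qquad\la w,1\ra=\la w',1\ra+o(1),\qquad\mathfrak d(w)\leq\|w'\|+o(1).
\]
Completing the square, the first three terms in \eqref{eq:quad} equal $-\la w',w'/\mathbf c\ra+o(1)$. By Cauchy--Schwarz,
\[
\la w,1\ra^2=\la w',1-tm\ra^2+o(1)\leq(V+o(1))\la w',w'/\mathbf c\ra+o(1).
\]
Finally, $\la w',w'/\mathbf c\ra\geq\sqrt{1-q}\,\|w'\|^2$. By the choice of $\kappa_0$, this proves \eqref{eq:SF}.
\end{proof}

\section{Proof of Theorem \ref{thm:SDP}}\label{sec:SDP}

Let $X$ be feasible and let $v\sim\mathcal N(0,X)$, with expectation $E_v$. Every coordinate $v_i$ is a standard Gaussian. Write $v=\alpha m+w$ with $w\perp m$, and put $b=\|w\|$. By \eqref{eq:null} and Lemma \ref{lm:dual},
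\[
\la v,(\Lambda-W)v\ra\geq\kappa_0b^2\mathfrak d(w/b)^2-C\eps\|v\|^2 .
\]
We average over $v$. Since $X_{ii}=1$, we have $N^{-1}\tr(\Lambda X)=N^{-1}\tr\Lambda$, which tends to $\mathcal V$ by \eqref{eq:val}. So whp, simultaneously for all feasible $X$,
\begin{equation}\label{eq:gap}
\frac1N\tr(WX)\leq\mathcal V+C\eps-\kappa_0E_v\big[b^2\mathfrak d(w/b)^2\big].
\end{equation}
Together with Lemma \ref{lm:primal}, this proves 1).

For 2), we claim the following. Given $\delta>0$, if $\eps$ is small enough, then whp every feasible $X$ with value at least $\mathcal V-\eps$ satisfies
\begin{equation}\label{eq:close}
|X/N-m\otimes m|\leq\delta .
\end{equation}
Suppose not. Then there is a sequence of realizations, with $\eps\to0$ and $N\to\infty$, along which \eqref{eq:close} fails, the empirical law of $\mathbf y$ converges to that of $y$, and $E_v[b^2\mathfrak d(w/b)^2]\to0$ by \eqref{eq:gap}. We have $E_v[\alpha^2\|m\|^2+b^2]=1$. Passing to a subsequence, the law of $(\alpha,b)$ converges to some $\pi$.

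Let $\psi$ be bounded and Lipschitz, and let $s\in\R$. The difference
\[
\frac1N\sum_{j=1}^N\psi(\mathbf y_j)e^{isv_j}-E\Big[\psi(y)\,e^{is\alpha f(y)-s^2b^2c(y)^2/2}\Big]
\]
is bounded by $C_{\psi,s}(1+|\alpha|+b)\mathfrak d(w/b)$, and also by $C_{\psi,s}\big(b+(1+|\alpha|)o(1)\big)$. Since $b\,\mathfrak d(w/b)\to0$ in probability, the difference tends to zero in probability, and hence in mean. As $E_ve^{isv_j}=e^{-s^2/2}$ and $\psi$ is arbitrary, we conclude by continuity in $y$ that
\[
\int e^{is\alpha f(y)-s^2b^2c(y)^2/2}\,d\pi(\alpha,b)=e^{-s^2/2}\qquad\text{for all }s,y\in\R .
\]
At $y=0$ we have $f=0$ and $c^2=1/(1-q)$. Uniqueness of the Laplace transform shows that $b^2=1-q$ holds $\pi$-almost surely.

Now $b^2$ is a nonnegative Gaussian quadratic form of mean at most one, so all its moments are bounded. It follows that
\[
E_vb^2\to1-q,\qquad E_v\alpha^2\to1,\qquad2\,|E_v\,w\otimes w|^2=\Var_v(b^2)\to0 .
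\]
By Cauchy--Schwarz, also $\|E_v[\alpha w]\|^2\leq E_v\alpha^2\,\|E_v\,w\otimes w\|_{\rm op}\to0$. Expanding $X/N=E_v\,v\otimes v$, we find $|X/N-m\otimes m|\to0$. This contradiction proves \eqref{eq:close}.

The matrix $m\otimes m$ has rank one, with eigenvalue $\|m\|^2\to q>0$. The coordinates of $m$ are independent copies of $f(y)$, whose mean is $\mu/\lambda>0$. Statement 2) therefore follows from \eqref{eq:close} by eigenvalue and eigenvector perturbation, on letting $\delta\to0$.

The proof applies to every solution of \eqref{eq:JMR} with $\mu,r>0$ and $q\in(0,1)$. The limits in 2) determine $q$ and $\mu$. The equation $q=Ef^2$ then determines $r$, since $Ef^2$ is strictly decreasing in $r$. Hence the solution from Lemma \ref{lm:ex} is the only one. \qed

\end{document}
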